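\documentclass[11pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{Res}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Per}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\title{The isoperimetric problem in asymptotically flat manifolds of arbitrary dimension with finitely many ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\noindent{\sc abstract}. We describe the large isoperimetric regions of a manifold of dimension $n\geq3$ with finitely many asymptotically flat ends, at least one of positive mass. The decay rate is any $\tau>(n-2)/2$, and the scalar curvature $R$ is only required to be integrable. Each region is bounded by an almost centered sphere in an end of largest mass and by a hypersurface that stays in a fixed compact set. We also compute the second term of the isoperimetric profile. With one end, of mass $m>0$, large isoperimetric regions are unique if $\limsup|x|^nR<2n(n-1)m$, and uniqueness can fail in the case of equality, even with $R\geq0$. Finally, in every dimension, isoperimetric regions exist for all volumes as soon as $R\geq0$ near infinity in one end.

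\bigskip
\centerline{{\bf AMS subject classification:} 49Q20, 53A10, 53C21, 49Q05.}
\tableofcontents

\section{Introduction}

Since Bray's thesis \cite{Bray} it has been understood that positive mass pulls large isoperimetric regions towards the center of an asymptotically flat end. Eichmair and Metzger \cite{EM1,EM2} proved this in all dimensions for one end that is $C^0$-asymptotic to Schwarzschild. Brendle and Eichmair \cite{BE} treated the doubled Schwarzschild manifold, and Mu\~noz Flores and Nardulli \cite{MFN} treated finitely many $C^0$-asymptotically Schwarzschild ends of positive mass. For one general asymptotically flat end of positive mass, large isoperimetric regions exist by work of Carlotto, Chodosh and Eichmair \cite{CCE}. Their position was determined in dimension three by Chodosh, Eichmair, Shi and Yu \cite{CESY} and by Yu \cite{Yu}, with arguments that depend on the Hawking mass. In higher dimensions the best result known to us is due to Eichmair and Koerber \cite{EK2}: if $n\leq7$, $\tau>n-3$, $R\geq0$ and the mass is positive, a large isoperimetric region either contains or avoids a given compact set. They leave open the range $\tau>(n-2)/2$.

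Here we locate the large isoperimetric regions in every dimension, for every $\tau>(n-2)/2$, for any number of ends, and without a sign condition on $R$. The main tool is the strong quantitative isoperimetric inequality of Fusco and Julin \cite{FJ}. It allows us to replace an arbitrary set by a coordinate ball with an error smaller than the effect of the mass, even when the boundary of the set crosses the core of the manifold. We then find the sharp upper bound on $|x|^nR$ that gives uniqueness, and we prove existence for all volumes when $R\geq0$ near infinity. No geometric flow and no positive mass theorem is used.

\subsection{Sets of finite perimeter}

All manifolds and metrics are smooth. We write $V_g$, $A_g$, $\Per_g$ for volume, area and perimeter, and omit $g$ when it is the metric of $M$. Sets are identified when they differ by a null set. We use representatives for which $\partial\Omega$ is the closure of the reduced boundary $\partial^*\Omega$. A sequence \textbf{converges in the sense of finite perimeter sets} if the characteristic functions converge in $L^1_{loc}$ and the perimeters converge to the perimeter of the limit. Our reference for this theory is \cite{Maggi}.

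In $\R^n$, the Euclidean metric is $\delta$, Lebesgue measure is $|\cdot|$, the unit sphere is $S$, and $\omega$ is the area of $S$.

\subsection{Isoperimetric profile and isoperimetric regions}

\begin{Def}
The \textbf{isoperimetric profile} of $M$ is $I_M(v):=\inf\{\Per(\Omega):V(\Omega)=v\}$. A set attaining the infimum is an \textbf{isoperimetric region}.
\end{Def}

The profile of $\R^n$ is denoted by $I_0$. Thus $I_0(\omega\rho^n/n)=\omega\rho^{n-1}$, and $I_0$ is strictly concave. We put $c_n:=(n-1)\omega/2$.

\subsection{Main Results}

The terminology is fixed in Definitions \ref{d:ids} and \ref{d:af}. Briefly, an end is \emph{admissible} if its metric differs by $o(|x|^{2-n})$ in $C^0$ from an asymptotically flat one. All asymptotically flat ends are admissible, and so are all the ends considered in \cite{MFN}.

\begin{Res}\label{t:1}
Let $(M^n,g)$, $n\geq3$, be an initial data set whose ends $E_1,\dots,E_l$ are admissible, with masses $m_1,\dots,m_l\in\R$. Put $m:=\max_im_i$ and write $v=\omega\rho^n/n$. Then
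\begin{equation}\label{e:profile}
I_M(v)=I_0(v)-c_n\max\{m,0\}\,\rho+o(\rho)\qquad\text{as }v\to\infty.
\end{equation}
If $m>0$, there are $V_0>0$ and a compact set $K\subset M$ with the following properties.
\begin{enumerate}
\item[(a)] Isoperimetric regions exist for every volume $v\geq V_0$.
\item[(b)] Each of them has the form $\Omega=G\setminus T$ where, for some $i$ with $m_i=m$, we have $G\Delta E_i\subset K$, and $T\subset E_i$ is the exterior of a smooth constant mean curvature sphere
\[
\Sigma=\{\rho(1+u(\theta))\theta:\theta\in S\}.
\]
Here $\|u\|_{C^2(S)}\to0$ as $v\to\infty$, uniformly in $\Omega$.
\item[(c)] Along any sequence of such regions with $v\to\infty$ and $i$ fixed, $G$ converges in the sense of finite perimeter sets to the largest minimizer of perimeter in the class
$\mathcal C_i:=\{G':G'\Delta E_i\text{ is bounded}\}$. If $l=1$, then $G=M$, so that $\partial\Omega=\Sigma$.
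\end{enumerate}
\end{Res}

\begin{Rem}
Formula \eqref{e:profile} says that Huisken's isoperimetric mass \cite{Hui}, read off from the profile, is $\max\{m,0\}$. For $n=3$ and one end see \cite{JL,CESY,Yu}. That the isoperimetric mass is never negative was observed in \cite{JLU}.
\end{Rem}

\begin{Rem}
Euclidean space shows that (b) fails for $m=0$. The rate $\tau=(n-2)/2$ cannot be allowed either. For this $\tau$, the pullback of $\delta$ by $x\mapsto(1+|x|^{-\tau})x$ near infinity has mass $\tau^2/2>0$, as in the examples of Denisov and Solov'ev \cite{DeS}, and both \eqref{e:profile} and (b) fail.
\end{Rem}

The next theorem concerns uniqueness.

\begin{Res}\label{t:2}
Let $n\geq 3$.
\begin{enumerate}
\item[(a)] Let $(M^n,g)$ be an initial data set with one end, asymptotically flat of mass $m>0$. If
\begin{equation}\label{e:threshold}
\limsup_{|x|\to\infty}|x|^nR(x)<2n(n-1)m,
\end{equation}
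then there is exactly one isoperimetric region of each sufficiently large volume.
\item[(b)] There is a complete metric on $\R^n$, asymptotically flat of every rate $\tau<n-2$, with $m=1$ and $0\leq|x|^nR\leq2n(n-1)$, that has infinitely many isoperimetric regions of volume $v_j$ for each term of a sequence $v_j\to\infty$.
\end{enumerate}
\end{Res}

\begin{Rem}\label{r:leaf}
With several ends uniqueness can fail by symmetry \cite{BE}. What remains true is that, in an asymptotically flat end satisfying \eqref{e:threshold}, the sphere $\Sigma$ is determined by the volume it encloses in that end (Lemma \ref{l:unique}). If $R=o(|x|^{-n})$ and the decay of $g$ holds up to third derivatives, Eichmair and Koerber \cite[Section 2]{EK1} foliate a neighborhood of infinity by constant mean curvature spheres that converge in $C^2$ to $S$ after rescaling. By the same lemma, $\Sigma$ is then a leaf of this canonical foliation.
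\end{Rem}

\begin{Rem}
For $n=3$ the metric in Theorem \ref{t:2}(b) satisfies the hypotheses of \cite[Theorem 1.1]{CESY} and of the case $R\geq0$ of the main theorem of \cite{Yu}, as stated in the arXiv versions. The uniqueness assertions there rest on the theory of the canonical foliation, and have to be read with a pointwise condition on $R$, such as the one in \cite{EK1}. The centering proved in those papers is not affected.
\end{Rem}

A sign condition near infinity removes the restriction to large volumes. No rate of decay and no mass is needed for this.

\begin{Res}\label{t:3}
Let $(M^n,g)$, $n\geq3$, be an initial data set. Suppose that, in at least one end, $R\geq0$ outside a compact set. Then isoperimetric regions exist for every volume $v>0$.
\end{Res}

For asymptotically flat $3$-manifolds with $R\geq0$ this is \cite[Proposition K.1]{CCE}. It is based on an inequality that Shi \cite{Shi} obtained from the inverse mean curvature flow. Proposition \ref{p:local} below is a local substitute for that inequality in all dimensions. The existence theorem for all volumes in \cite{MFN} has a different hypothesis, namely convergence to Schwarzschild faster than $|x|^{-2n}$, and neither statement contains the other.

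\section{Proof of Theorems \ref{t:1}, \ref{t:2} and \ref{t:3}}

\subsection{Definitions and notations}

\begin{Def}\label{d:ids}
An \textbf{initial data set} is a complete connected Riemannian manifold $(M^n,g)$ without boundary in which the complement of some bounded open set is a disjoint union of \textbf{ends} $E_1,\dots,E_l$, $l\geq1$. Each end has a chart $x:E_i\to\R^n\setminus B_1$ in which
\[
|g-\delta|+|x||\partial g|+|x|^2|\partial^2g|\to0\qquad\text{as }|x|\to\infty.
\]
We put $\tilde B^i_r:=\{p\in E_i:|x(p)|<r\}$.
\end{Def}

\begin{Def}\label{d:af}
A metric $\hat g$ on an end is \textbf{asymptotically flat} if its scalar curvature is integrable and
\[
|\hat g-\delta|+|x||\partial\hat g|+|x|^2|\partial^2\hat g|=O(|x|^{-\tau})\qquad\text{for some }\tau>\tfrac{n-2}2 .
\]
Its \textbf{mass} is
\[
m=\frac1{2(n-1)\omega}\lim_{r\to\infty}\int_{|x|=r}(\partial_j\hat g_{ij}-\partial_i\hat g_{jj})\frac{x^i}{|x|}.
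\]
An end of an initial data set is \textbf{admissible of mass $m$} if $|g-\hat g|=o(|x|^{2-n})$ for such a $\hat g$. It is \textbf{asymptotically flat} if one can take $\hat g=g$.
\end{Def}

Besides standard elliptic theory and the regularity of almost minimizers, we use two results. The first is Nardulli's generalized existence theorem, combined with the boundedness of isoperimetric regions \cite[Theorems 1 and 3]{Nar}; see also \cite{MFN} and \cite[Proposition 4.2]{EM1}. For an initial data set all limit manifolds at infinity are Euclidean, and $I_0$ is subadditive, so it takes the following form.

\begin{Thm}[Generalized existence]\label{t:gen}
Let $M$ be an initial data set and $v>0$. There are a bounded, possibly empty, set $\Omega\subset M$ and a number $v_\infty\geq0$ such that
\begin{equation}\label{e:gen}
V(\Omega)+v_\infty=v,\qquad\Per(\Omega)+I_0(v_\infty)\leq I_M(v).
\end{equation}
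\end{Thm}

\begin{Thm}[Fusco--Julin {\cite[Theorem 1.1]{FJ}}]\label{t:FJ}
Let $\Omega\subset\R^n$ have finite perimeter, outer normal $\nu$, and $|\Omega|=|B_\rho|$. Put $D:=\Per_\delta(\Omega)-\omega\rho^{n-1}$. There is $a\in\R^n$ such that, with $N:=(x-a)/|x-a|$,
\begin{equation}\label{e:FJ}
\rho^{-n-1}|\Omega\Delta B_\rho(a)|^2+\int_{\partial^*\Omega}|\nu-N|^2\leq C(n)D.
\end{equation}
\end{Thm}

Integrals, derivatives and norms in a chart are Euclidean unless we say otherwise.

\subsection{A quantitative isoperimetric inequality in one end}\label{s:key}

Fix an admissible end of mass $m$. After decreasing $\tau$ we have $\frac{n-2}2<\tau<\frac{n-1}2$, and in particular $\tau<n-2$. Let $\chi:\R\to[0,1]$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. For large $r_0$ define on all of $\R^n$
\[
g':=\delta+\chi(|x|/r_0)(g-\delta),\qquad h:=\chi(|x|/r_0)(\hat g-\delta),\qquad\sigma:=(r_0^2+|x|^2)^{1/2}.
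\]
Then $|h|+\sigma|\partial h|\leq C\sigma^{-\tau}$ with $C$ independent of $r_0$. Put
\[
U:=\dv h-\nabla\tr h,\qquad s:=\dv U.
\]
At infinity $s=R_{\hat g}+O(|x|^{-2-2\tau})$. Therefore
\begin{equation}\label{e:s}
s\in L^1(\R^n),\qquad\int_{\R^n}s=2(n-1)\omega m=4c_nm.
\end{equation}
For $Y=x-a$ we have the identity
\begin{equation}\label{e:div}
\dv\big((\tr h)Y-hY\big)=(n-1)\tr h-U\cdot Y.
\end{equation}

\begin{Prop}\label{p:key}
Fix $r_0$ sufficiently large. For $\Omega,\rho,D,a$ as in Theorem \ref{t:FJ},
\begin{equation}\label{e:key}
\Per_{g'}(\Omega)\geq I_0(V_{g'}(\Omega))+\frac D2-c_nm\Big(1-\frac{|a|^2}{\rho^2}\Big)_+\rho-o(\rho)
\end{equation}
as $\rho\to\infty$, uniformly in $\Omega$. Moreover,
\begin{equation}\label{e:ball}
\Per_{g'}(B_\rho)=I_0(V_{g'}(B_\rho))-c_nm\rho+o(\rho).
\end{equation}
\end{Prop}

\begin{proof}
Put $B:=B_\rho(a)$, $F:=\Omega\Delta B$ and
\[
\Theta:=\rho^{\frac{n-1}2-\tau}D^{1/2}+r_0^{-\tau}D\ \leq\ 2r_0^{-\tau}D+r_0^\tau\rho^{n-1-2\tau}.
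\]
The constants $C$ do not depend on $r_0$ or $\Omega$; the terms $o(\rho)$ may depend on $r_0$. We apply the divergence theorem on $\Omega$, $B$ and $F$ to bounded fields that are smooth away from $a$ and have integrable divergence on these sets. This is justified by cutting off near $a$ and near infinity.

\emph{Step 1: weighted areas.} Since $1=\nu\cdot N+\frac12|\nu-N|^2$, the divergence theorem for $\zeta N$ and \eqref{e:FJ} give
\begin{equation}\label{e:weight}
\int_{\partial^*\Omega}\zeta\leq\int_\Omega\Big(|\nabla\zeta|+\frac{(n-1)\zeta}{|x-a|}\Big)+CD\sup\zeta
\end{equation}
for every smooth $\zeta\geq0$ that is bounded with its gradient. Take $\zeta=\sigma^{-\beta}$ with $0<\beta<n-1$. The integrand on the right is at most $C(|x|^{-1-\beta}+|x-a|^{-1-\beta})$, so by rearrangement
\begin{equation}\label{e:beta}
\int_{\partial^*\Omega}\sigma^{-\beta}\leq C\rho^{n-1-\beta}+Cr_0^{-\beta}D.
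\end{equation}
With $\beta=2\tau$, the Cauchy--Schwarz inequality and \eqref{e:FJ} yield
\begin{equation}\label{e:tilt}
\int_{\partial^*\Omega}\sigma^{-\tau}|\nu-N|\leq C\Theta.
\end{equation}

The function $\eta:=|h|^2+|g'-\delta-h|$ is $o(|x|^{2-n})$, and $\sup\eta\to0$ as $r_0\to\infty$. For each $\eps\in(0,1)$ we have $\eta\leq\eps\sigma^{2-n}+\zeta_\eps$, where $\zeta_\eps$ is smooth with compact support and $0\leq\zeta_\eps\leq\sup\eta$. For $\zeta=\zeta_\eps$ the volume integral in \eqref{e:weight} is bounded independently of $\Omega$ and $a$. Using \eqref{e:beta} with $\beta=n-2$, and rearrangement for the second estimate, we get
\begin{equation}\label{e:eta}
\int_{\partial^*\Omega}\eta\leq o(\rho)+C(r_0^{2-n}+\sup\eta)D,\qquad\int_\Omega\eta=o(\rho^2).
\end{equation}

\emph{Step 2: a Hardy inequality for $F$.} We claim that
\begin{equation}\label{e:hardy}
W_1+W_2\leq C\Theta,\quad\text{where}\quad W_1:=\int_F\sigma^{-1-\tau},\quad W_2:=\int_F\sigma^{-\tau}\Big(\frac1{|x-a|}+\frac1\rho\Big).
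\end{equation}
The field $Z:=\sigma^{-1-\tau}(x-(x\cdot N)N)$ is orthogonal to $N$ and satisfies $|Z|\leq\sigma^{-\tau}$. Since $\dv(x-(x\cdot N)N)=(n-1)(1-x\cdot N/|x-a|)$, we have
\[
\dv Z\geq(n-2-\tau)\sigma^{-1-\tau}-(n-1)\frac{\sigma^{-\tau}}{|x-a|}.
\]
As $Z$ is tangent to $\partial B$, its flux through $\partial^*F$ is bounded by the left side of \eqref{e:tilt}. Because $\tau<n-2$, it follows that $W_1\leq C\Theta+CW_2$.

Next, as in \cite{FJ}, the divergence theorem and $|\Omega|=|B|$ give
\[
\frac12\int_{\partial^*\Omega}|\nu-N|^2=D+(n-1)\int_F\Big|\frac1{|x-a|}-\frac1\rho\Big|.
\]
So $F\cap B_{\rho/2}(a)$ contributes at most $Cr_0^{-\tau}D$ to $W_2$. On the rest of $F$ the integrand of $W_2$ is at most $3\sigma^{-\tau}/\rho\leq\eps\sigma^{-1-\tau}+C_\eps\rho^{-1-\tau}$, and $\rho^{-1-\tau}|F|\leq C\Theta$ by \eqref{e:FJ}. Thus $W_2\leq\eps W_1+C_\eps\Theta$. A small fixed $\eps$ proves \eqref{e:hardy}.

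\emph{Step 3: replacing $\Omega$ by $B$.} The area element of $g'$ on $\partial^*\Omega$ is
\[
\big(\det g'\cdot g'^{ij}\nu_i\nu_j\big)^{1/2}=1+\tfrac12(\tr h-h(\nu,\nu))+O(\eta)=1+X\cdot\nu+O(\sigma^{-\tau}|\nu-N|+\eta),
\]
where $X:=\frac12((\tr h)N-hN)$. The fluxes of $X$ through $\partial^*\Omega$ and $\partial B$ differ by at most $\int_F|\dv X|\leq C(W_1+W_2)$. Hence
\[
\Per_{g'}(\Omega)=\omega\rho^{n-1}+D+\int_{\partial B}X\cdot N+O\Big(\Theta+\int_{\partial^*\Omega}\eta\Big).
\]
Likewise $V_{g'}(\Omega)=|B|+\frac12\int_B\tr h+O(\rho W_2)+o(\rho^2)$. By concavity of $I_0$,
\begin{equation}\label{e:concave}
I_0(V_{g'}(\Omega))\leq\omega\rho^{n-1}+\frac{n-1}{2\rho}\int_B\tr h+C\Theta+o(\rho).
\end{equation}
Fix $r_0$ so large that the multiples of $D$ in these errors add up to at most $D/2$. Since $n-1-2\tau<1$, we obtain
\[
\Per_{g'}(\Omega)-I_0(V_{g'}(\Omega))\geq\frac D2+L-o(\rho),\qquad L:=\int_{\partial B}X\cdot N-\frac{n-1}{2\rho}\int_B\tr h.
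\]

\emph{Step 4: the mass.} This last computation is of the kind used for coordinate spheres in \cite{FST,CESY,EK1}. By \eqref{e:div} and one more integration by parts,
\[
L=-\frac1{2\rho}\int_BU\cdot(x-a)=-\frac\rho4\int_{\R^n}\Big(1-\frac{|x-a|^2}{\rho^2}\Big)_+s(x)\,dx.
\]
The weight differs from its value at $x=0$ by at most $\min\{1,2|x|/\rho\}$. By \eqref{e:s} and dominated convergence, $L=-c_nm(1-|a|^2/\rho^2)_+\rho+o(\rho)$ uniformly in $a$. This proves \eqref{e:key}.

For $\Omega=B_\rho$ we have $a=0$, $D=0$ and $V_{g'}(B_\rho)-|B_\rho|=O(\rho^{n-\tau})$. The use of concavity in \eqref{e:concave} then loses only $O(\rho^{n-1-2\tau})=o(\rho)$, which proves \eqref{e:ball}.
\end{proof}

\subsection{Isoperimetric regions of large volume}

In this subsection $M$ is as in Theorem \ref{t:1} and $v=\omega\rho^n/n$. We argue along an arbitrary sequence $v\to\infty$ and pass to subsequences freely.

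\begin{Lem}\label{l:conc}
Formula \eqref{e:profile} holds. If $m>0$ and the pairs $(\Omega,v_\infty)$ satisfy \eqref{e:gen}, then $v_\infty=o(v)$ and $V(\Omega\Delta\tilde B^i_\rho)=o(v)$ for some $i$ with $m_i=m$.
\end{Lem}

\begin{proof}
Balls far out in an end give $I_M\leq I_0$. The volume and perimeter of $\tilde B^i_r$ differ by $O(1)$ from those of $B_r$ in the metric $g'$ of the end $E_i$. So \eqref{e:ball} gives the inequality $\leq$ in \eqref{e:profile}.

Let $(\Omega,v_\infty)$ satisfy \eqref{e:gen}; such pairs exist by Theorem \ref{t:gen}. Choose one $r_0$ for all ends, and put $\Omega_j:=\Omega\cap E_j\cap\{|x|>2r_0\}$ and $v_j:=V(\Omega_j)$. Then
\begin{equation}\label{e:split}
\sum_{j=1}^lv_j+v_\infty=v-O(1),\qquad\sum_{j=1}^l\Per(\Omega_j)+I_0(v_\infty)\leq I_M(v)+O(1).
\end{equation}
Regard $\Omega_j$ as a subset of $(\R^n,g')$. Proposition \ref{p:key} implies
\begin{equation}\label{e:rough}
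\Per(\Omega_j)\geq I_0(v_j)-C(1+v_j^{1/n}),
\end{equation}
which is trivial for bounded $v_j$. Thus $\sum_jI_0(v_j)+I_0(v_\infty)\leq I_0(v)+O(\rho)$. Divide by $I_0(v)$. Strict concavity shows that one of $v_1,\dots,v_l,v_\infty$ is $v-o(v)$ and the others are $o(v)$. For the small pieces the error in \eqref{e:rough} is $o(\rho)$.

If the large term is $v_\infty$, then \eqref{e:split} and subadditivity give $I_M(v)\geq I_0(v)-o(\rho)$. If it is $v_i$, let $\rho_i,D,a$ be the data of $\Omega_i$ in Theorem \ref{t:FJ}. Then $\rho_i/\rho\to1$, and \eqref{e:key} gives
\[
I_M(v)\geq I_0(v)+\frac D2-c_nm_i\Big(1-\frac{|a|^2}{\rho_i^2}\Big)_+\rho-o(\rho).
\]
In both cases \eqref{e:profile} follows. When $m>0$, the upper bound excludes the first case, and in the second it forces $m_i=m$, $|a|=o(\rho)$ and $D=o(\rho)$. Now apply \eqref{e:FJ}.
\end{proof}

\begin{Lem}\label{l:fix}
There are $c,\Lambda>0$ such that, for large $\rho$, the conditions $V(F\Delta\tilde B^i_\rho)\leq c\rho^n$, $\Per(F)\leq2\omega\rho^{n-1}$ and $|z|\leq c\rho^n$ imply
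\[
I_M(V(F)+z)\leq\Per(F)+\Lambda|z|/\rho.
\]
\end{Lem}

\begin{proof}
Let $\phi_t$ be the flow of $Y=\zeta(|x|/\rho)x$ in $E_i$, where $\zeta$ is a cutoff supported in $(1/2,2)$ and equal to one on $[3/4,4/3]$. The covariant derivative of $Y$ is bounded independently of $\rho$. For $|t|\leq1/4$ we therefore have $\Per(\phi_tF)\leq(1+C|t|)\Per(F)$ and
\[
\frac d{dt}V(\phi_tF)=\int_{\phi_tF}\dv_gY\,dV_g\geq\frac d{dt}V(\tilde B^i_{e^t\rho})-Cc\rho^n\geq4c\rho^n,
\]
if $c$ is small. So the volume $V(F)+z$ is reached at a time $|t|\leq|z|/(4c\rho^n)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:1}]
It remains to prove (a), (b) and (c), so let $m>0$.

(a) Take $(\Omega,v_\infty)$ from Theorem \ref{t:gen}. The two lemmas give $v_\infty=o(\rho^n)$ and
\[
\Per(\Omega)+I_0(v_\infty)\leq I_M(v)\leq\Per(\Omega)+\Lambda v_\infty/\rho.
\]
Since $v_\infty/\rho=o(1)I_0(v_\infty)$, we have $v_\infty=0$ for large $v$. Then $\Omega$ is isoperimetric of volume $v$.

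(b) Let $\Omega$ be any isoperimetric region of volume $v$. Lemma \ref{l:conc} applies to $(\Omega,0)$ and selects the end $E_i$. By Lemma \ref{l:fix},
\begin{equation}\label{e:almost}
\Per(\Omega)\leq\Per(F)+\frac\Lambda\rho V(F\Delta\Omega)\qquad\text{whenever }V(F\Delta\Omega)\leq\frac c2\rho^n.
\end{equation}
(If $\Per(F)>2\omega\rho^{n-1}$ this is obvious.) The usual density estimates follow \cite[Theorem 21.11]{Maggi}. That is, there are $r_1,c_1>0$ independent of $v$ with the following property. If $p\in\partial\Omega$ lies in an end, $|x(p)|\geq r_1$ and $r\leq c_1\min\{|x(p)|,\rho\}$, then both $\Omega$ and its complement have volume at least $c_1r^n$ in the coordinate ball of radius $r$ about $p$.

As $V(\Omega\Delta\tilde B^i_\rho)=o(\rho^n)$, every boundary point with $|x|\geq\rho/4$ must lie in $E_i$ and satisfy $|x|=\rho+o(\rho)$. Rescale by $1/\rho$. On annuli the metrics converge to $\delta$ in $C^2$, while the sets are uniform almost minimizers by \eqref{e:almost} and converge in measure to the unit ball. By the regularity theorem for almost minimizers (\cite[Chapter 26]{Maggi}, and \cite{DS} for variable integrands), this part of the boundary is a single graph over $S$ that tends to $S$ in $C^{1,\alpha}$ for some $\alpha>0$. Its mean curvature is constant, and bounded by \eqref{e:almost}. Schauder estimates give smoothness and a uniform $C^{2,\alpha}$ bound, hence convergence in $C^2$. This is the sphere $\Sigma$.

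Let $T$ be its exterior and $G:=\Omega\cup T$. Then $\Omega=G\setminus T$ and $\Per(\Omega)=\Per(G)+A(\Sigma)$. Put $z:=V(G\Delta E_i)=o(\rho^n)$. Inequality \eqref{e:almost} with $F=E_i\setminus T$, and the Euclidean isoperimetric inequality in each end, give
\[
\Per(G)\leq C+\Lambda z/\rho,\qquad z^{\frac{n-1}n}\leq C(\Per(G)+1).
\]
Since $z/\rho=o(1)z^{(n-1)/n}$, both $z$ and $\Per(G)$ are bounded. A point $p\in\partial G$ in an end has $|x(p)|<\rho/4$. If $|x(p)|\geq r_1$, the density estimates give $|x(p)|^n\leq Cz$. So $\partial G$ stays in a fixed compact set. As $z$ is finite, the same holds for $G\Delta E_i$.

(c) Fix $G'\in\mathcal C_i$. Inequality \eqref{e:almost} with $F=G'\setminus T$ gives $\Per(G)\leq\Per(G')+O(1/\rho)$. By compactness and lower semicontinuity, a subsequence of the sets $G$ converges in the sense of finite perimeter sets to a minimizer $G_\infty$ in $\mathcal C_i$.

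Let now $G'$ be any minimizer. From $\Per(G\cup G')+\Per(G\cap G')\leq\Per(G)+\Per(G')$ we get $\Per(G\cup G')\leq\Per(G)$. Suppose that $v$ is large and $V(G'\setminus G)>0$. Then $(G\cup G')\setminus T$ has no more perimeter than $\Omega$, and its volume exceeds $v$ by a bounded positive amount. We restore the volume by replacing $\Sigma$ with $t\Sigma$ for some $t\in(1/2,1)$. These spheres have positive mean curvature, so the perimeter strictly decreases, which is a contradiction. Hence $G'\subset G$ for large $v$, and $G'\subset G_\infty$. So $G_\infty$ is the largest minimizer, and the whole sequence converges. When $l=1$, the choice $G'=M$ gives $G=M$.
\end{proof}

\subsection{Uniqueness and its failure}

The next lemma uses the Lyapunov--Schmidt reduction as in \cite{EK1}. We compute the Hessian of the reduced area on the perturbed sphere itself. This needs only two derivatives of the metric and keeps the scalar curvature term explicit.

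\begin{Lem}\label{l:unique}
Let $E$ be an asymptotically flat end of mass $m>0$ satisfying \eqref{e:threshold}. Let $\Sigma_j,\Sigma_j'\subset E$ be constant mean curvature spheres that enclose the same volume in $E$. Suppose that $\Sigma_j/\rho_j$ and $\Sigma'_j/\rho_j$ are graphs converging to $S$ in $C^2$, where $\rho_j\to\infty$. Then $\Sigma_j=\Sigma_j'$ for large $j$.
\end{Lem}

\begin{proof}
We drop $j$, and adjust $\rho$ by a factor $1+o(1)$ so that the coordinate sphere of radius $\rho$ also encloses this volume. We use the notation of Section \ref{s:key} with $\hat g=g$. Put $\tilde h(y):=h(\rho y)$ and $\gamma:=\delta+\tilde h$, and let $\tilde U,\tilde s$ be formed from $\tilde h$. On $\{1/2\leq|y|\leq2\}$ we have $\|\tilde h\|_{C^2}=O(\eps)$, where $\eps:=\rho^{-\tau}$. Note that $\eps^2=o(\rho^{2-n})$.

\emph{Reduction.} Let $|\xi|\leq1/4$, and let $u\in W^{2,2n}(S)$ be small and orthogonal to the first spherical harmonics. Let $\Omega(\xi,u)$ be the domain bounded by $\Sigma(\xi,u):=\{\xi+(1+u(\theta))\theta\}$, and set
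\[
\mathcal L(\xi,u,\lambda):=A_\gamma(\Sigma(\xi,u))-\lambda\big(V_\gamma(\Omega(\xi,u))-V_\gamma(B_1)\big).
\]
Regard $(\partial_u\mathcal L,\partial_\lambda\mathcal L)$ as a map with values in $L^{2n}_\perp(S)\times\R$, where $\perp$ means orthogonal to the first harmonics. It differs from its Euclidean counterpart by $O(\eps)$ in $C^1$. Indeed, mean curvature is affine in $\nabla^2u$, with coefficients depending on $u,\nabla u,\gamma,\partial\gamma$. The Euclidean map is independent of $\xi$ and vanishes at $(u,\lambda)=(0,n-1)$. Its derivative there is the isomorphism
\[
(u,\lambda)\mapsto\Big(-\Delta_Su-(n-1)u-\lambda,\ -\int_Su\Big).
\]
By the implicit function theorem, the equations $\partial_u\mathcal L=0=\partial_\lambda\mathcal L$ have a unique solution $(u_\xi,\lambda_\xi)$ in a fixed neighborhood of $(0,n-1)$. Moreover $(u_\xi,\lambda_\xi-n+1)$ and its first $\xi$-derivatives are $O(\eps)$ in $W^{2,2n}\times\R$, hence in $C^1\times\R$. Put $\Phi(\xi):=\mathcal L(\xi,u_\xi,\lambda_\xi)$.

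Each of the two rescaled spheres can be written as $\Sigma(\xi,u)$ with $\xi=o(1)$ and $\|u\|_{C^2}=o(1)$, by choosing the center so as to remove the first harmonics. Its mean curvature is a constant close to $n-1$, so $u=u_\xi$ and $\nabla\Phi(\xi)=0$. It suffices to show that $\Phi$ is strictly convex on a fixed ball about $0$.

\emph{The Hessian.} Let $e$ be a unit vector, $\Sigma=\partial\Omega=\Sigma(\xi,u_\xi)$, and let $\nu$ be the Euclidean normal. With $Y:=y-\xi$ we have $\nu=Y+O(\eps)$ on $\Sigma$. Since $\partial_u\mathcal L$ and $\partial_\lambda\mathcal L$ vanish, and $\int_\Sigma e\cdot\nu=0$,
\[
\partial_e\Phi=\int_\Sigma\partial_e\big(\det\gamma\cdot\gamma^{ij}\nu_i\nu_j\big)^{1/2}-\lambda_\xi\int_\Sigma\big(\sqrt{\det\gamma}-1\big)\,e\cdot\nu,
\]
where $\partial_e$ in the first integral acts only on $\gamma$. The derivative of the right side with respect to $(u,\lambda)\in C^1\times\R$ is $O(\eps)$. When we differentiate again, the variation of $(u_\xi,\lambda_\xi)$ therefore contributes $O(\eps^2)$. With $b:=\partial_e^2\tilde h$, and writing $\simeq$ for equality up to $O(\eps^2)$, we get
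\begin{align*}
2\partial_e^2\Phi&\simeq\int_\Sigma\big((\tr b)Y-bY\big)\cdot\nu-(n-1)\int_\Sigma(\partial_e\tr\tilde h)\,e\cdot\nu
=-\int_\Omega\partial_e^2\tilde U\cdot Y\\
&=-\int_\Sigma(\partial_e\tilde U\cdot Y-\tilde U\cdot e)\,e\cdot\nu
\simeq-\int_\Sigma\big((e\cdot Y)\partial_e\tilde U-(\tilde U\cdot e)e\big)\cdot\nu.
\end{align*}
The two middle equalities are exact. The first is \eqref{e:div} for $b$, and the second uses $\partial_eY=e$. The field
\[
(e\cdot Y)(\partial_e\tilde U-\tilde se)+\tilde U-(\tilde U\cdot e)e
\]
is divergence free on $\R^n$. Consequently
\begin{equation}\label{e:hess}
2\partial_e^2\Phi=\int_\Omega\tilde s-\int_\Sigma(e\cdot\nu)^2\tilde s+O(\eps^2).
\end{equation}
By \eqref{e:s} the first integral is $\rho^{2-n}(2(n-1)\omega m+o(1))$. On $\Sigma$ we have $\tilde s(y)=\rho^2R(\rho y)+O(\eps^2)$. By \eqref{e:threshold} we can choose $\kappa>0$ and $\xi_0\in(0,1/4)$ such that $|x|^nR\leq\kappa$ near infinity and $\kappa(1-\xi_0)^{-n}<2n(n-1)m$. For $|\xi|\leq\xi_0$ and large $\rho$,
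\[
2\rho^{n-2}\partial_e^2\Phi\geq2(n-1)\omega m-\frac{\omega\kappa}{n(1-\xi_0)^n}-o(1)>0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:2}]
Part (a) follows from Theorem \ref{t:1} and Lemma \ref{l:unique}.

For (b), choose $\beta\in C^\infty_c((-1,1))$ with $0\leq\beta\leq\beta(0)=1$ and $\int\beta=1$. Define $\mu$ by $\mu(0)=0$ and
\[
r\mu'(r)=n\sum_{j\geq1}\beta\big(nj(j+1)(\log r-2j)\big).
\]
The summands have disjoint supports, contained in $\{r>6\}$. We have $0\leq\mu<1$ and $\mu(r)\to\sum_j\frac1{j(j+1)}=1$. Also $r^k\mu^{(k)}=O((\log r)^{2k})$ for every $k$. On $\R^n$, with $r=|x|$, consider
\[
g=\frac{dr^2}{1-2\mu(r)r^{2-n}}+r^2g_S.
\]
Its scalar curvature $R=2(n-1)r^{1-n}\mu'$ is integrable, and $0\leq r^nR\leq2n(n-1)$. The metric is asymptotically flat of every rate $\tau<n-2$, with derivatives of all orders, and has mass $1$.

On the centered sphere of radius $r$, the first spherical harmonics have mean zero and are eigenfunctions of the stability operator with eigenvalue
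\[
\frac{n-1}{r^2}-|\mathrm{II}|^2-\mathrm{Ric}(\nu,\nu)=\frac{n-1}{r^n}(n\mu-r\mu').
\]
At $r_j=e^{2j}$ we have $r\mu'=n>n\mu$. So $B_{r_j}$ is unstable under volume preserving variations and is not isoperimetric. By Theorem \ref{t:1}, for large $j$ there is an isoperimetric region of volume $v_j:=V(B_{r_j})$, bounded by a single sphere. It is not $B_{r_j}$, so it is not invariant under $SO(n)$. Since this group of isometries is connected, the orbit of the region is infinite.
\end{proof}

\subsection{Existence for all volumes}

As in \cite{BE,MFN,CCE}, it is enough to find regions of any prescribed volume, far out in an end, that do at least as well as Euclidean balls. For the Schwarzschild metric they were constructed in \cite[Proposition 12]{BE}. The next proposition provides them in general. A related local rigidity theorem, in which the volume is not prescribed, is due to Cheng \cite{Cheng}. Expanding a weighted integral of $R$ in a divergence free gauge is a method familiar from scalar curvature rigidity; see \cite{BM}.

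\begin{Prop}\label{p:local}
For $n\geq3$ there is $\eps_n>0$ with the following property. Let $g$ be a metric on $\overline B_2\subset\R^n$ with $\|g-\delta\|_{C^2}\leq\eps_n$ and $R\geq0$. Then there is a domain $\Omega\subset\subset B_2$ with $V_g(\Omega)=|B_1|$ and $\Per_g(\Omega)\leq\omega$. The inequality is strict unless $\Omega$ is isometric to the Euclidean unit ball.
\end{Prop}

\begin{proof}
Let $\|g-\delta\|_{C^2}\leq\eps$ with $\eps>0$ small. Put $B:=B_1$ and $f:=(1-|x|^2)/2$. All constants depend only on $n$.

\emph{Step 1: coordinates.} We claim that there is an embedding $\Psi=\mathrm{id}+X:\overline B\to B_2$ with $\|X\|_{C^{2,1/2}}\leq C\eps$ such that, as a matrix, $\Psi^*g=e^{2\psi}e^k$, where $\psi$ is a function, $k$ is symmetric, and
\begin{equation}\label{e:gauge}
\tr k=0,\quad\dv k=0\ \text{ in }B,\qquad kx=0\ \text{ on }S,\qquad\int_S\psi=\int_S\psi x^i=0 .
\end{equation}

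Consider first the linear problem. Given a symmetric matrix field $b\in C^{1,\alpha}(\overline B)$, we want $X$ such that $b+DX+DX^T=2\psi I+k$ with \eqref{e:gauge}. Let $\mathring b$ and $\mathcal KX$ be the trace free parts of $b$ and $DX+DX^T$. For $n\geq3$ the trace free Korn inequality $\|X\|_{H^1}\leq C(\|\mathcal KX\|_{L^2}+\|X\|_{L^2})$ holds \cite{Dain}. So $\int_B|\mathring b+\mathcal KX|^2$ has a unique minimizer orthogonal to the conformal Killing fields. Its Euler--Lagrange equations are the conditions on $k=\mathring b+\mathcal KX$. This boundary value problem is coercive, hence elliptic, and Schauder theory \cite{ADN} gives $\|X\|_{C^{2,\alpha}}\leq C\|b\|_{C^{1,\alpha}}$. The conformal Killing field $cx+2(a\cdot x)x-|x|^2a$ has divergence $nc+2n\,a\cdot x$. Adding such a field, we obtain the conditions on $\psi$. This defines a bounded linear operator $b\mapsto X=\mathcal Tb$ for each $\alpha\in(0,1)$.

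Now write $\log((\mathrm{id}+X)^*g)=DX+DX^T+b(X)$. For small $X$ we have $\|b(X)\|_{C^{1,1/2}}\leq C(\eps+\|X\|^2_{C^{2,1/2}})$. So, for suitable $C_1$ and small $\eps$, the map $X\mapsto\mathcal Tb(X)$ preserves the convex set $\{\|X\|_{C^{2,1/2}}\leq C_1\eps\}$. In the $C^{2,1/4}$ topology this set is compact and the map is continuous. Schauder's fixed point theorem proves the claim. Note that $\|\psi\|_{C^{1,1/2}}+\|k\|_{C^{1,1/2}}\leq C\eps$.

\emph{Step 2: the boundary.} Let $Z=P(k)kx$, where $P$ is an entire power series. Both $Z$ and $kx$ vanish on $S$, so their tangential derivatives vanish there. Hence
\begin{equation}\label{e:Z}
\dv Z=x\cdot\partial_rZ=P(0)\,x\cdot\partial_r(kx)=P(0)\dv(kx)=0\qquad\text{on }S.
\end{equation}
The metric $e^k$ has determinant one. The unit normal of the centered spheres in this metric is $(x+Z)/(|x|^2+x\cdot Z)^{1/2}$, with $Z=e^{-k}x-x$. By \eqref{e:Z}, the sphere $S$ has normal $x$, the Euclidean area element, and mean curvature $n-1$ for $e^k$. Its area element and mean curvature for $\Psi^*g$ are therefore
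\begin{equation}\label{e:H}
e^{(n-1)\psi},\qquad H=(n-1)e^{-\psi}(1+\partial_r\psi)=(n-1)(1+\partial_r\psi-\psi)+O(\eps|\psi|).
\end{equation}

\emph{Step 3: the scalar curvature.} Let $\Gamma$ denote the Christoffel symbols of $\bar g:=e^k$. Since $\det\bar g=1$,
\[
e^{2\psi}R\circ\Psi=-\partial_i\partial_j\bar g^{ij}+\bar g^{ij}\Gamma^a_{ib}\Gamma^b_{ja}-2(n-1)\partial_i(\bar g^{ij}\partial_j\psi)-(n-1)(n-2)\bar g^{ij}\partial_i\psi\,\partial_j\psi.
\]
This holds in the sense of distributions, as one sees by approximating $\Psi$ in $C^2$ by smooth maps. Write $e^{-k}=I-k+\frac12k^2+k_3$. A direct expansion gives the first of the following identities, and $\dv k=0$ gives the second:
\[
\bar g^{ij}\Gamma^a_{ib}\Gamma^b_{ja}=-\tfrac14|\nabla k|^2+\tfrac12\partial_jk_{ia}\partial_ik_{ja}+O(\eps|\nabla k|^2),\qquad\partial_i\partial_j(k^2)_{ij}=\partial_jk_{ia}\partial_ik_{ja}.
\]
The mixed terms cancel, and we obtain $-\dv J=w$ with
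\begin{equation}\label{e:w}
J:=e^{-k}\nabla\psi+\frac{\dv k_3}{2(n-1)},\qquad
w=\frac{e^{2\psi}R\circ\Psi}{2(n-1)}+(1+O(\eps))\Big(\frac{n-2}2|\nabla\psi|^2+\frac{|\nabla k|^2}{8(n-1)}\Big).
\end{equation}
Both $J$ and $w$ are continuous on $\overline B$, and $0\leq w\leq C\eps$. Thus
\begin{equation}\label{e:weak}
\int_B\zeta w=\int_BJ\cdot\nabla\zeta-\int_S\zeta\,J\cdot x\qquad\text{for all }\zeta\in C^1(\overline B).
\end{equation}
We measure all errors by
\[
Q:=\int_Bfw+\int_S\psi^2\leq C\eps.
\]
Integrating by parts twice gives $\int_Bf\,\partial_jk_{ia}\partial_ik_{ja}=\int_Bx\cdot\dv(k^2)=-\int_B|k|^2$. As $R\geq0$, it follows that
\begin{equation}\label{e:k}
\int_B|k|^2\leq\int_Bf|\nabla k|^2\leq CQ,\qquad\int_S|k|^6=\int_B\dv(|k|^6x)\leq C\eps^4Q.
\end{equation}
By \eqref{e:Z} we have $x\cdot\dv k_3=-\tr k_3$ on $S$. Hence
\begin{equation}\label{e:J}
J=\nabla\psi-k\nabla\psi+O(\eps|k|^2)\ \text{ in }B,\qquad J\cdot x=\partial_r\psi+O(|k|^3)\ \text{ on }S.
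\end{equation}

\emph{Step 4: three test functions.} Write $\psi=p+q$, with $p$ harmonic and $q=0$ on $S$. Schauder estimates give $\|p\|_{C^1}+\|q\|_{C^1}\leq C\eps$, so $|q|\leq C\eps f$. By \eqref{e:gauge}, $p=\sum_{\ell\geq2}p_\ell$ with $p_\ell$ a homogeneous harmonic polynomial of degree $\ell$. With $a_\ell:=\int_Sp_\ell^2$ we have
\[
\int_S\psi^2=\sum a_\ell,\qquad\int_Bp^2=\sum\frac{a_\ell}{2\ell+n},\qquad\int_Bf|\nabla p|^2=\sum\frac{\ell a_\ell}{2\ell+n}.
\]

First take $\zeta=q$ in \eqref{e:weak}. This gives $\|\nabla q\|_{L^2}^2\leq C\eps Q+C\eps\|k\|_{L^2}\|\nabla q\|_{L^2}$, and so
\begin{equation}\label{e:q}
\|q\|^2_{H^1(B)}\leq C\eps Q.
\end{equation}
From \eqref{e:w}, \eqref{e:q} and $R\geq0$ we get
\begin{equation}\label{e:coercive}
\int_Bfw\geq\sum_{\ell\geq2}\frac{(n-2)\ell}{2(2\ell+n)}a_\ell-C\sqrt\eps\,Q,\qquad\text{and hence}\qquad Q\leq C\int_Bfw.
\end{equation}

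Next take $\zeta=f$. By \eqref{e:gauge}, $\int_Bkx\cdot\nabla\psi=0$ and $\int_Bx\cdot\nabla\psi=-n\int_B\psi$. So
\begin{equation}\label{e:mean}
\int_Bfw=n\int_B\psi+O(\eps Q).
\end{equation}

Finally, define on $S$
\[
\varphi(\theta):=-(n-1)\int_0^1p(t\theta)t^{n-2}dt=-\sum_{\ell\geq2}\frac{n-1}{\ell+n-1}p_\ell(\theta).
\]
Then $\int_S\varphi=0$, $\|\varphi\|_{C^1}\leq C\eps$ and $\|\varphi\|^2_{H^1(S)}\leq CQ$. Take $\zeta=|x|^2\varphi(x/|x|)$. On the ray through $\theta$, the set where $|\zeta|>\sqrt\eps f$ has length at most $2|\varphi(\theta)|/\sqrt\eps$. Since $0\leq w\leq C\eps$,
\[
\int_B|\zeta|w\leq\sqrt\eps\int_Bfw+C\sqrt\eps\int_S\varphi^2\leq C\sqrt\eps\,Q.
\]
Combine \eqref{e:weak} with $\int_S\varphi\,\partial_rp=\int_B\nabla p\cdot\nabla\zeta$, and use \eqref{e:k}, \eqref{e:J} and \eqref{e:q}. The result is
\begin{equation}\label{e:flux}
\int_S\varphi\,\partial_rq=\int_B\nabla q\cdot\nabla\zeta-\int_B\zeta w+O(\eps Q)=O(\sqrt\eps\,Q).
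\end{equation}

\emph{Step 5: the domain.} Let $\phi:=\varphi+c$, with a constant $|c|\leq\sqrt\eps$. For $0\leq t\leq1$ the map
\[
S\ni\theta\mapsto\Psi(\theta)+t\phi(\theta)e^{-n\psi(\theta)}D\Psi(\theta)\theta
\]
is $C^1$-close to the inclusion. It bounds a domain, with $g$-volume $V(t)$ and $g$-perimeter $A(t)$. By \eqref{e:H}, \eqref{e:q} and \eqref{e:mean},
\begin{align*}
A(0)&=\int_Se^{(n-1)\psi}=\omega+\frac{(n-1)^2}2\sum a_\ell+O(\eps Q),\\
V(0)&=\int_Be^{n\psi}=|B|+\int_Bfw+\frac{n^2}2\sum\frac{a_\ell}{2\ell+n}+O(\sqrt\eps\,Q).
\end{align*}
The initial velocity is normal, with speed $\phi e^{-(n-1)\psi}$. So $V'(0)=\omega c$ and $A'(0)=\int_SH\phi$.

The second derivatives are integrals of quadratic forms in $(\phi,\nabla\phi)$. Their coefficients involve two derivatives of $g$ and $\Psi$, and one derivative of $\psi$ and $t\phi$. They are thus within $O(\sqrt\eps)$ of the coefficients for the Euclidean graphs $(1+t\phi)\theta$ at $t=0$. Up to errors $O(\sqrt\eps\|\phi\|_{H^1}^2)$, uniformly in $t$,
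\[
A''(t)=\int_S|\nabla\phi|^2+(n-1)(n-2)\phi^2,\qquad V''(t)=(n-1)\int_S\phi^2.
\]
In particular $V(1)=|B|+\omega c+O(Q+c^2)$. By the intermediate value theorem we can choose $c=O(Q)$ with $V(1)=|B|$. Let $\Omega$ be the corresponding domain at $t=1$.

Apply Taylor's formula to $\mathcal F:=A-(n-1)V$. The terms containing $c$ are $O(\eps Q)$. The eigenvalue of $-\Delta_S-(n-1)$ in degree $\ell$ is $(\ell-1)(\ell+n-1)$. So \eqref{e:H} and \eqref{e:flux} give
\begin{align*}
\mathcal F(1)-\mathcal F(0)&=(n-1)\int_S(\partial_rp-p)\varphi+\frac12\int_S\big(|\nabla\varphi|^2-(n-1)\varphi^2\big)+O(\sqrt\eps\,Q)\\
&=-\frac{(n-1)^2}2\sum\frac{\ell-1}{\ell+n-1}a_\ell+O(\sqrt\eps\,Q).
\end{align*}
Inserting the values of $A(0)$ and $V(0)$, we find
\begin{align*}
\frac{\Per_g(\Omega)-\omega}{n-1}&=\sum_{\ell\geq2}\Big(\frac{n-1}2-\frac{n^2}{2(2\ell+n)}-\frac{(n-1)(\ell-1)}{2(\ell+n-1)}\Big)a_\ell-\int_Bfw+O(\sqrt\eps\,Q)\\
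&=\sum_{\ell\geq2}\frac n{\ell+n-1}\cdot\frac{(n-2)\ell}{2(2\ell+n)}a_\ell-\int_Bfw+O(\sqrt\eps\,Q).
\end{align*}
Since $\frac n{\ell+n-1}\leq\frac n{n+1}$ for $\ell\geq2$, both parts of \eqref{e:coercive} together show that
\[
\frac{\Per_g(\Omega)-\omega}{n-1}\leq-\Big(\frac1{n+1}-C\sqrt\eps\Big)\int_Bfw\leq0
\]
for small $\eps$. If $\Per_g(\Omega)=\omega$, then $Q=0$. In that case $k$, $\psi$ and $\phi$ vanish, and $\Psi$ is an isometry from the Euclidean ball onto $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:3}]
Take $(\Omega,v_\infty)$ from Theorem \ref{t:gen}. If $v_\infty=0$, then $\Omega$ is the required region. Otherwise write $v_\infty=|B_r|$, and choose a coordinate ball $B_{2r}(a)$ far out in the end where $R\geq0$. For large $|a|$ it is disjoint from the bounded set $\Omega$, and after rescaling by $1/r$ it satisfies the hypotheses of Proposition \ref{p:local}. So it contains a domain $\Omega'$ with $V(\Omega')=v_\infty$ and $\Per(\Omega')\leq I_0(v_\infty)$. By \eqref{e:gen}, the set $\Omega\cup\Omega'$ has volume $v$ and perimeter at most $I_M(v)$.
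\end{proof}

\end{document}
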